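\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\EE}{\mathbb E}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sE}{\mathsf E}
\newcommand{\s}{\mathsf s}
\newcommand{\ii}{\mathrm i}
\newcommand{\Vor}{\operatorname{Vor}}

\title{Icosahedral quasicrystalline Gibbs states in 3-dimensional continuum mixtures with finite-range central forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
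\maketitle

\begin{abstract}
We construct a mixture of finitely many species of point particles in $\RR^3$, interacting through radial pair potentials of finite range, that is an icosahedral quasicrystal at positive temperature. Every ergodic Gibbs state has Bragg peaks at the twelve vertices of a regular icosahedron, and no extremal Gibbs state is periodic. Both properties persist under all small changes of the temperature, the activities and the radial potentials. The model has no underlying lattice and no preferred direction, and it admits dislocations, grain boundaries and voids. The proof uses a renormalization group for phonons and phasons in which the block spins sit on random nets, so that Euclidean invariance is exact at every scale.
\end{abstract}

\section{Introduction}

Atoms move in continuous space, and the forces between them are invariant under translations and rotations. To deduce from the Gibbs distribution that such forces can produce positional order is an old problem of mathematical physics~\cite{Simon,BL}. The icosahedral alloys found by Shechtman et al.~\cite{SBGC} added a second problem, since their Bragg peaks are incompatible with any period.

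Rigorous work on quasicrystals at positive temperature has mostly dealt with lattice gases. Van Enter, Mi\c{e}kisz and Zahradn\'{\i}k~\cite{EMZ} obtained non-periodic Gibbs states on $\mathbb Z^3$ with exponentially decaying interactions. Mi\c{e}kisz and Taati~\cite{MT}, whose paper is our starting point, obtained them on $\mathbb Z^4$ with finite-range interactions. They single out dimension three as the fundamental case, and they note that the lattice is an abstraction of a question about continuous space. A lattice removes the phonons and the rotations, and it cannot carry a five-fold axis. Without this abstraction the question reads:
\begin{quote}
\emph{Can finite-range central forces between particles in $\RR^3$ make a quasicrystal the equilibrium state at positive temperature, without fine tuning?}
\end{quote}

We know of no published example. Some related results are the following.

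In the continuum at zero temperature, Flatley and Theil~\cite{FT} proved face-centered cubic crystallization for certain two- and three-body forces. At positive temperature, orientational order has been proved for models constrained to resemble a given lattice away from defects~\cite{HMR,Aumann}. Order in the presence of dislocations has been proved for three-dimensional models with linearized elasticity~\cite{BCHMR,GT}. For interactions of very long range, Israel's convexity method~\cite{Israel} produces many kinds of order. In the plane, translation symmetry is unbroken for large classes of potentials~\cite{Richthammer}.

In physics, icosahedral order is described by an elasticity theory with three phonon and three phason fields~\cite{Bak,KKL,Levine}. The random tiling picture~\cite{Henley} proposes that this theory holds at positive temperature. Whether a given isotropic potential stabilizes such a phase is delicate even numerically. The potentials of Engel et al.~\cite{Engel} assemble into icosahedral quasicrystals in simulations, but recent coexistence computations find these to be metastable~\cite{DDN}.

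We answer the question affirmatively, for an open set of mixtures (Theorem~\ref{thm:main}). There are three ingredients.
\begin{enumerate}
\item Phonon--phason elasticity, viewed as a Gaussian field observed with noise.
\item Random nets with an isometry-invariant law, built from Poisson clouds and Linial's local coloring~\cite{Linial}.
\item A renormalization step that shrinks every small isotropic perturbation of the elastic model on such a net.
\end{enumerate}
The third ingredient is proved here in full, but its ideas have precedents. It follows the block-spin and polymer methods of Gaw\c{e}dzki and Kupiainen~\cite{GK}, Brydges and Yau~\cite{BY} and Balaban~\cite{Balaban}. Integration in stages is borrowed from Olivieri and Picco~\cite{OP}. The removal of sparse defects is a form of Balaban's large-field operation, and it parallels the argument of G\'acs and Reif~\cite{GR} used in~\cite{MT}. The additional difficulty here is that the broken symmetries move space itself, so a fixed grid of blocks would destroy them.

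Section~\ref{sec:informal} describes the model in words. Section~\ref{sec:ingredients} presents the ingredients, Section~\ref{sec:construction} defines the mixture, and Section~\ref{sec:main} contains the main theorem. The renormalization step is proved in Appendix~\ref{app}.

\section{Informal description}\label{sec:informal}

An ideal icosahedral quasicrystal is specified by an orientation and six phases. Three combinations of the phases translate the pattern, and the other three are phasons. Imagine a dense, disordered cloud of points, some of which carry a local value of the orientation and the phases. We call these values \emph{marks}. Nearby marks pay an elastic energy if they do not belong to one ideal quasicrystal.

This is a many-body model, but a mixture with central pair forces can imitate it. The species of a particle is a finite description, up to isometry, of its surroundings. Two particles attract if their descriptions agree with each other and with their distance, and repel otherwise. Any change of the radial potentials is then an \emph{isotropic} perturbation of the marked cloud.

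At large scales such a perturbation can change the wavelength and the elastic constants. It cannot create a phason strain, because no nonzero phason strain is invariant under the icosahedral group. It cannot pin the phases either, because a translation by many wavelengths, combined with a tiny thermal fluctuation, spreads them uniformly over the six-dimensional torus. In three dimensions the fluctuations of the phases at successive scales are summable, and order follows.

\section{Ingredients of the construction}\label{sec:ingredients}

Everything depends on a large parameter $\ell$, through
\[
M=\ell^{\theta},\quad r=\lceil\log^2\ell\rceil,\quad \rho=r^{12},\quad
\tau=M^{10},\quad P=M^{20},\quad \varepsilon=M^{-200},\quad g=\ell^{-1/2}.
\]
The letters $C,c$ denote positive absolute constants, independent of $\theta$. We fix $\theta>0$ small and then take $\ell$ large. We write $a\lesssim b$ for $a\le r^Cb$. A quantity is \emph{negligible} if it is at most $M^C\ell^{-1/8}$, which is smaller than all the fixed powers of $1/M$ that occur. The closed $a$-neighborhood of a set $Z$ is $Z^a$. Finite arbitrary choices are always made uniformly at random and averaged over, so that they respect isometries.

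\subsection{Ideal quasicrystals and their elasticity}

Let $\varphi$ be the golden ratio. Let $\sA_0$ be the icosahedron formed by the cyclic permutations of $(0,\pm1,\pm\varphi)$, let $H\subset O(3)$ be its symmetry group, and let $\LL$ be the additive group it generates. A star denotes the conjugation $\sqrt5\mapsto-\sqrt5$. The pairs $(k,k^*)$, $k\in\LL$, form a lattice in $\RR^6$. So the characters of $\LL$ are the maps $k\mapsto e^{\ii(k\cdot u+k^*\cdot w)}$, and they form a six-dimensional torus. The five neighbors of a vertex $k$ add up to $\sqrt5\,k$. Hence multiplication by $\varphi^3=2+\sqrt5$ is an automorphism of $\LL$, and $\LL$ is dense in $\RR^3$.

A \emph{field} is a map $U=(u,w):\RR^3\to\RR^3\times\RR^3$. Its \emph{strain} is $e(U)=(\operatorname{sym}\nabla u,\nabla w)$, and it is \emph{rigid} if $e(U)=0$. An element $\gamma\in H$ acts by $\gamma$ on space and on $u$, and by $\gamma^*$ on $w$. These two irreducible representations are inequivalent, since a rotation by $2\pi/5$ has traces $\varphi$ and $1-\varphi$ in them. Therefore
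\begin{equation}\label{eq:schur}
\text{every $H$-invariant strain is a multiple of }\mathbf 1=(\mathrm{Id},0).
\end{equation}

A \emph{window} $a=(x,s)$ has a center $x$ and a scale $s\in\{1,M\}$. Let $b_a$ be a fixed smooth radial probability density, rescaled to have support $B(x,s/10)$, and put
\[
\Pi_aU=\Big(s^{1/2}\!\int b_au,\ \ s^{1/2}\!\int b_aw,\ \ s^{3/2}\!\int b_a\operatorname{skew}\nabla u\Big)\in\RR^9 .
\]
Let $Q$ be a symmetric $H$-invariant operator on strains with $\frac14\le Q\le4$. Define $\cL$ by $\langle U,\cL U\rangle=\int\langle Qe(U),e(U)\rangle$. In the \emph{Gaussian model}, $U$ is centered with covariance $\cL^{-1}$, and a window reports $\Pi_aU$ plus an independent standard Gaussian vector.

A \emph{system} is a finite set $\cS$ of windows with data $Y=(Y_a)$. Let $\Pi=(\Pi_a)_{a\in\cS}$, and let $\pi(Y)$ be the Gaussian density of the data. The conditional mean $\bar U$ of the field minimizes the integral of
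\[
q(U)=\tfrac12\langle Qe(U),e(U)\rangle+\tfrac12\sum\nolimits_ab_a|Y_a-\Pi_aU|^2 .
\]
The conditional covariance is $G_0$, where $G_t=(\cL+t+\Pi^*\Pi)^{-1}$. With $A_t=\Pi(\cL+t)^{-1}\Pi^*$ we have
\begin{equation}\label{eq:formulas}
\bar U=\cL^{-1}\Pi^*(1+A_0)^{-1}Y,\qquad
(\cL+t)^{-1}-G_t=(\cL+t)^{-1}\Pi^*(1+A_t)^{-1}\Pi(\cL+t)^{-1}.
\end{equation}
Define the free energy density
\[
\hh(z)=q(\bar U)(z)+\frac12\int_0^\infty\operatorname{tr}\big[(\cL+t)^{-1}-G_t\big](z,z)\,dt+\frac92\log(2\pi)\sum_ab_a(z).
\]
All three terms are non-negative. The full trace of $(\cL+t)^{-1}-G_t$ is $-\frac d{dt}\log\det(1+A_t)$, so
\begin{equation}\label{eq:total}
\int_{\RR^3}\hh=-\log\pi(Y).
\end{equation}
By Fourier transformation, the functions $(\cL+t)^{-1}\Pi_a^*$ and their derivatives in space and in $Q$ are bounded by $C/(1+t)$. Hence $\hh\le C|\cS|^2(1+\max|Y_a|)^2$. Moreover $\hh$ is smooth in $z$, $Q$, the centers and the data, with derivatives bounded by $C|\cS|^C(1+\max|Y_a|)^2$.

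A \emph{pose} is a pair $(\sA,\chi)$, where $\sA$ is a rotated copy of $\sA_0$ and $\chi$ is a character of the group generated by $\sA$. Poses form a compact nine-dimensional manifold $\cP$ on which $O(3)$ acts. A \emph{mark} is a pose attached to a point of space. Fix a wavenumber $\kappa\in[\ell/4,4\ell]$. To \emph{transport} a mark by a vector $d$ means to multiply $\chi(k)$ by $e^{\ii\kappa k\cdot d}$. An ideal quasicrystal is the family of all transports of one mark.

A \emph{chart} consists of a center $z$, a matrix $O\in O(3)$ and a character $\chi_0$ of $\LL$. In it, a point $x$ has position $\bar x=O^{-1}(x-z)$. For a skew matrix $\Omega$, the mark at $x$ with coordinates $Y=(u,w,\Omega)$ is $(O'\sA_0,\chi)$, where
\begin{equation}\label{eq:chart}
O'=Oe^{-g\Omega/\kappa},\qquad
\chi(O'k)=\chi_0(k)\,e^{\ii(\kappa k\cdot\bar x+gk\cdot u+gk^*\cdot w)} .
\end{equation}
We regard $Y$ as the datum of the window $(\bar x,1)$. For a mark of scale $M$ we use the window $(\bar x,M)$ and the coordinates $(M^{1/2}u,M^{1/2}w,M^{3/2}\Omega)$. When lengths are measured in units of $M$, these are the coordinates~\eqref{eq:chart} for the parameters $M\ell$ and $M\kappa$.

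The \emph{size} of a mark in a chart is the least norm of its coordinates. The \emph{chart of a mark} is the one centered at it in which it has size zero; it is unique up to $H$. We integrate over marks with the invariant measure of $\cP$, normalized to be Lebesgue measure at $Y=0$. Its mass lies between $1$ and $\ell^C$.

We use the following consequence of~\eqref{eq:chart} throughout. As long as distances and sizes are at most $M^C$, a change of chart does three things, apart from moving the center and acting by $H$. It rotates positions by a negligible angle. It subtracts $\Pi_a\varrho$ from the coordinates, for a rigid field $\varrho$. It adds an error that is negligible in $C^1$.

\subsection{Random nets}\label{sec:nets}

We work on a large cubic torus $\TT$. A \emph{cloud} $\xi$ is a set of points, each with a \emph{name} in $\{1,\dots,2^r\}$. It is \emph{valid} if
\begin{itemize}
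\item[(V1)] any two points are more than $2^{-r}$ apart, and have different names if they are within $r^{11}$;
\item[(V2)] every point has at most $r$ others within distance $1/4$;
\item[(V3)] the closed unit balls around the points cover space.
\end{itemize}
The Poisson cloud of intensity $r$ with uniform names violates these conditions in a given unit ball with probability at most $e^{-cr}$. Let $\nu$ be its law conditioned on validity. By the Lov\'asz local lemma~\cite{AS}, validity has probability at least $e^{-|\TT|}$.

A cloud satisfying (V1) and (V2) can be \emph{completed} to a valid one. While something is uncovered, add a uniformly random point at distance less than $1/2$ from the uncovered set, with a random admissible name. When $j$ additions remain, the available volume is at least $cj$. Summing over the $n!$ orders, the density of a given outcome with $n$ new points is at most $C^n$.

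For all $n$ and $\Delta$ there are $n$ subsets of a set of $C\Delta^2\log n$ elements, none contained in the union of $\Delta$ others~\cite{Linial}. Take $n=2^r$ and $\Delta=Cr^4$, and assign the subsets to the names. The \emph{color} of a point of a valid cloud is the least element of its subset that belongs to the subset of no other point within $20r$. There are at most $Cr^9$ colors, and points of one color are more than $20r$ apart.

Go through the colors in order, and keep a point if no point kept earlier lies within distance $1$. The result is the \emph{net} of $\xi$. It is $1$-separated and $2$-dense, and membership is decided within distance $r^{10}$. We write $\psi$ for an assignment of marks to the net points.

For $z\in\TT$, take the chart of the nearest mark and the system formed by the marks in $B(z,r)$. Let $p(z)$ be their largest size. The \emph{elastic energy density} is
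\begin{equation}\label{eq:h}
h(z)=(1-\vartheta)\,\hh(\bar z)+\vartheta P^3,\qquad \vartheta=\min\{1,(p(z)/P-1)_+\}.
\end{equation}
It is bounded, non-negative and invariant under isometries. Let $\bar p(z)$ be defined as $1+\min\{p(z),P\}$, but with the ball $B(z,\rho)$ in place of $B(z,r)$.

\subsection{The renormalization step}

A \emph{defect} is a net point together with one of the labels \emph{soft} and \emph{hard}. For a set $X$ of defects, $X_{\rm h}$ denotes the hard ones. An \emph{expansion} of a function $F(\xi,\psi)$ with \emph{radius} $\rho$, \emph{weight} $\alpha$ and \emph{cost} $\tau$ is an identity
\begin{equation}\label{eq:expansion}
F=\mathrm{const}\cdot e^{-\int_\TT(h+v)}\sum_XK(X)
\end{equation}
with the following properties.
\begin{itemize}
\item[(E1)] $K(\varnothing)=1$, and $K(X\cup X')=K(X)K(X')$ if $\operatorname{dist}(X,X')>2\rho$. The real numbers $v(z)$ and $K(X)$ depend only on the points and marks in $B(z,\rho)$ and $X^\rho$, respectively. They are given by isometry-invariant rules that do not depend on the torus, once it is large compared with these sets.
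\item[(E2)] $|K(X)|\le\alpha^{|X|}\exp\big(-\tau|X_{\rm h}|+\int_{X_{\rm h}^\rho}h\big)$.
\end{itemize}
Thus a hard defect may cancel the elastic energy in a \emph{hole} of radius $\rho$, at the price $\tau$. A dislocation is a line of such holes. We say that $F$ is \emph{of class $\ell$}, with parameters $(\kappa,Q)$, if it has an expansion with the above $\rho$ and $\tau$, with $\alpha=\varepsilon^2$, and with $|v|\le\varepsilon\bar p^{\,3}$.

Primes refer to the parameter $\ell'=M\ell$. A \emph{coarse} cloud $\xi'$ is one that is valid for $\ell'$ when lengths are measured in units of $M$.

\begin{theorem}[Renormalization step]\label{thm:rg}
Let $F$ be of class $\ell$, with $\ell/2\le\kappa\le2\ell$ and $\frac12\le Q\le2$. There is a translation-covariant probability density $T(\psi'\mid\xi,\psi,\xi')$ for the marks of a coarse cloud with the following properties.
\begin{itemize}
\item[(a)] In units of $M$, the function $F'(\xi',\psi')=\int FT\,d\psi\,\nu(d\xi)$ is of class $\ell'$. Its parameters do not depend on the torus, and $|\kappa'/M-\kappa|\lesssim g\varepsilon$, $|Q'-Q|\lesssim\varepsilon$.
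\item[(b)] Let $y$ be a coarse net point with $\int_{B(y,M)}h\le\tau$. With $T$-probability at least $1-e^{-\ell}$, the mark $\psi'_y$ has size at most $M^C$ in the chart of the mark of $\psi$ nearest to $y$.
\end{itemize}
\end{theorem}

\section{Construction: from marked clouds to a mixture}\label{sec:construction}

A \emph{mixture} has a finite set $S$ of species, activities $\zeta_\s>0$, a hard-core diameter $r_0$ and a range $R_0$. Particles of species $\s,\s'$ at distance $d$ have energy $+\infty$ if $d\le r_0$, energy $V_{\s\s'}(d)=V_{\s'\s}(d)$ if $r_0<d\le R_0$, and energy $0$ otherwise. The functions $V_{\s\s'}$ are bounded and measurable, and we compare them in the supremum norm. Gibbs states at inverse temperature $\beta$ are defined by the DLR equations.

Fix $\ell$ and put $\kappa=\ell$, $Q=1$, $r_0=2^{-r}$ and $R_0=2R=r^{11}$. Constants $C_\ell$ depend only on $\ell$. We shall choose a large $\varpi$, then a small mesh $\eta$, and then a large $\Gamma$. The mesh is a power of $1/2$, and distances are rounded up to its multiples. Partition $\cP$ into finitely many cells of positive measure and diameter at most $\eta$.

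\begin{enumerate}
\item[(i)] Let $x$ be a net point of a valid marked cloud. Consider the triples of points within distance $10$ whose Gram determinant about $x$, computed from rounded distances, exceeds $1$. Such triples exist by (V3). Orthonormalize the first one, in the order of names, to get $O_x\in O(3)$. The \emph{label} of $x$ is the cell containing $O_x^{-1}\psi_x$. The \emph{tag} of a cloud point is its name, together with its label if it is a net point.
\item[(ii)] The \emph{record} of a point consists of its tag and a list of the tags and rounded distances of all other points within $R$. Its \emph{species} consists of its own record and the records of the points within $R/2$. Let $S$ be the finite set of species that occur. Replacing each point by a particle of its species gives the \emph{code} of the marked cloud.
\item[(iii)] Two particles at distance $d\le R$ \emph{match} if each lists the tag of the other at the rounded value of $d$ and, in case $d\le R/2$, holds a copy of the other's record. They \emph{clash} if they are within $R$ and do not match, or are within $2R$ and have the same name. Let $N_*$ bound the number of particles that the hard core allows in a ball of radius $2R$. Put $V=-\Gamma$ for a match, $V=N_*\Gamma$ for a clash, and $V=0$ otherwise.
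\item[(iv)] For each $\s\in S$ fix a valid marked cloud with a point $x$ of species $\s$. Let $W_\s$ be the volume of the Voronoi cell of $x$ in the cloud, and $E_\s$ the integral of $h$ over it. Let $d_\s$ be the length of the list of $x$, and $m_\s$ the measure of its label ($1$ if there is none). Put $\beta=1$ and
\[
\zeta_\s=r2^{-r}m_\s\exp(-E_\s+\varpi W_\s-\Gamma d_\s/2).
\]
\item[(v)] In the same marked cloud, transport the nearest mark to $x$, obtaining $(\sA,\chi)$. The \emph{scattering weight} of $\s$ is the real number $c_\s=\sum_{k\in\sA}\chi(k)$.
\end{enumerate}

Note that $V$ depends only on the two species and the distance.

\begin{proposition}[The mixture is of class $\ell$]\label{prop:mixture}
Given $\delta>0$, one can choose $\varpi,\eta,\Gamma$ so that the following holds for all $(\beta,\zeta,V)$ in a neighborhood of the above values. There is a translation-covariant Markov kernel taking a particle configuration $\omega$ on $\TT$ to a valid marked cloud $(\xi,\psi)$ and a set $X$ of soft defects, such that $\omega$ equals the code of $(\xi,\psi)$ outside $X^{5R}$. The image of the Gibbs distribution on $\TT$ has density $\mathrm{const}\cdot e^{-\int(h+v)}K(X)$ with respect to $\nu(d\xi)\,d\psi$. Here {\rm(E1)} holds, $|v|\le\delta$ and $0\le K(X)\le\delta^{|X|}$.
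\end{proposition}

\begin{proof}
In this proof $o(1)$ refers to $\eta\to0$. By compactness, a species determines the points and marks within $R/2$ up to an isometry and an error $o(1)$. The function~\eqref{eq:h} is bounded. It is continuous in these data unless the nearest mark changes or a mark crosses $\partial B(z,r)$, and this affects a set of $z$ of volume $o(1)$. So in any code, $E_\s$ and $W_\s$ are correct up to $o(1)$.

Call a particle \emph{faulty} if it is in a clash or has an unmatched entry in its list. Call it \emph{sound} if no faulty particle, itself included, lies within $R$. The species of a sound particle describes its actual surroundings. In particular, it has a label exactly when the rule of Section~\ref{sec:nets} puts it in the net. If two particles match the same entry of a list, they clash, and each clash is counted in this way at most $N_*$ times. So the terms containing $\Gamma$, including those in the activities, add up to an energy of at least $\Gamma/2$ per faulty particle. For a code they cancel.

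Let $D$ be the union of the set of faulty particles and the set not covered by the unit balls around the particles. Delete the particles in $D^{10}$ and complete the rest to a valid cloud $\xi$. Outside $D^{2R}$, choose each mark uniformly among those with the given label. Inside $D^{2R}$, choose it uniformly in $\cP$. Let $X$ be the set of net points in $D^2$, so that $D\subset X^2$.

If $X=\varnothing$, then $\omega$ is the code of $(\xi,\psi)$. The Voronoi volumes add up to $|\TT|$, so the density is $\mathrm{const}\cdot e^{-\int(h+v)}$. Here $v$ collects the errors $(1+\varpi)o(1)$ and the change of $(\beta,\zeta,V)$, each spread over a unit ball around its particle. For general $X$, the configuration $\omega$ arises from the code by changes in $X^{5R}$. Changes near distant parts of $X$ are independent. So the ratio $K(X)$ of the two densities satisfies (E1).

To bound $K(X)$ we integrate over these changes. The set $X^{5R}$ holds at most $C_\ell|X|$ particles, and the species of the sound ones are determined by positions and tags. So the positions, the tags, the completion, the energies $E_\s$ and the errors contribute at most $C_\ell^{|X|}$. There are at most $C_\ell$ unsound particles per faulty one. For large $\Gamma$, a factor $e^{-\Gamma/4}$ per faulty particle pays for the sum over their species and for their factors $e^{\varpi W_\s}$. Another factor $e^{-\Gamma/4}$ per faulty particle remains. The Voronoi cells of sound particles have radius at most $1+o(1)$. So we also gain $e^{-\varpi}$ per unit volume at distance more than $2$ from all particles.

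Take a $100$-separated subset of $X$ with at least $c|X|$ elements. For each $x$ in it, one of the following holds.
\begin{itemize}
\item There is a faulty particle within $2R$.
\item There is no particle within distance $5$.
\item The balls of radius $1+o(1)$ around the particles cover $B(x,2)$, but those of radius $1$ do not.
\end{itemize}
In the last case the particles in $B(x,5)$, which were all deleted and are integrated over, lie in a set of Lebesgue--Poisson measure $o(1)$. Hence
\[
K(X)\le C_\ell^{|X|}\big(e^{-\Gamma/C_\ell}+e^{-\varpi}+o(1)\big)^{c|X|}.\qedhere
\]
\end{proof}

\section{Quasicrystalline Gibbs states at positive temperature}\label{sec:main}

Translation-invariant Gibbs states of a mixture exist, and their ergodic components are Gibbs states. Every Gibbs state decomposes into extremal ones, which are the tail-trivial ones~\cite{Ruelle,Preston}.

\begin{theorem}[Icosahedral Gibbs states]\label{thm:main}
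There are a finite set $S$, numbers $0<r_0<R_0$, real weights $(c_\s)_{\s\in S}$ and a non-empty open set of triples $(\beta,\zeta,V)$ such that, for each triple in this set and some $\kappa_\infty>0$ depending on it, the following holds.
\begin{itemize}
\item[(a)] For every ergodic translation-invariant Gibbs state $\mu$ on $\RR^3$ there is a rotated copy $\sA$ of the icosahedron $\sA_0$ such that, for all twelve $k\in\sA$, the Bragg amplitude
\[
a(k,\omega)=\lim_{L\to\infty}\frac1{L^3}\sum_{(x,\s)\in\omega,\ x\in[0,L]^3}c_\s\,e^{-\ii\kappa_\infty k\cdot x}
\]
exists and is nonzero for $\mu$-almost every $\omega$.
\item[(b)] Almost every extremal component of a translation-invariant Gibbs state is invariant under no nonzero translation. In particular, there are continuum many extremal Gibbs states.
\item[(c)] No extremal Gibbs state is invariant under a three-dimensional lattice of translations.
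\end{itemize}
\end{theorem}

\begin{proof}
Take $\ell_1$ large, and apply Proposition~\ref{prop:mixture} with $\delta$ small in terms of $\ell_1$. Theorem~\ref{thm:rg} can be iterated, because the changes of $Q$ and $\kappa/\ell$ are summable. Level $n$ has parameter $\ell_n$, length unit $\lambda_n=\ell_n/\ell_1$ and wavenumber $\kappa_n$. The numbers $\kappa_n/\lambda_n$ converge to some $\kappa_\infty>0$. On a torus of side $L$, we sample $\omega$ and then, successively, any fixed number of marked clouds $(\xi_n,\psi_n)$. The clouds with $n\ge2$ are independent of all that precedes them. The density $F_n\ge0$ of the $n$-th marked cloud is of class $\ell_n$.

\emph{Step 1: the energy is small at every level.} Fix $n$, use its units and drop the index. Let $\cV=|\TT|$, and normalize the constant in~\eqref{eq:expansion} to $1$.

An ideal quasicrystal becomes periodic after adding a linear field whose gradient tends to $0$ as $L\to\infty$. Consider marks within distance $1$ of this configuration, in coordinates. For them $h\lesssim1$, so (E2) gives $|K(X)|\le\alpha^{|X|}$. Since $\alpha\rho^3$ is small, the convergent cluster expansion~\cite{KP} gives $\sum K(X)\ge e^{-\cV}$. On a cube of side $r$, the function $h$ agrees up to a negligible error with $\hh$ for the marks in the concentric cube of side $5r$ (Lemma~\ref{lem:screen}). By~\eqref{eq:total} and $\log\det(1+A_0)\le\operatorname{tr}A_0$, its integral over the cube is at most $Cr^3$. Hence $\int F\,d\psi\,d\nu\ge e^{-C\cV}$.

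Put
\[
\Theta=\frac1{|B(0,20M)|}\int_\TT\min\Big\{\frac\tau2,\int_{B(z,20M)}h\Big\}\,dz .
\]
For every $X$ we have $\Theta\le\tau|X_{\rm h}|+\int_{\TT\setminus X_{\rm h}^\rho}h$. So $Fe^\Theta\le e^{\cV}$, and therefore $\EE e^\Theta\le\ell^{C\cV}$. At level $1$ the same argument gives $\EE\,\delta^{-|X|/2}\le\ell_1^{C\cV}$. It also shows that $\xi_1$ has density at most $\ell_1^{C\cV}$ with respect to the Poisson cloud.

Now let $\mu$ be an ergodic Gibbs state. Restrict it to a cube of side $L-2R_0$, place the cube in the otherwise empty torus, and translate it uniformly at random. By the DLR equations and the hard core, the resulting law has density at most $e^{O(L^2)}$ with respect to the Gibbs distribution on the torus. This is also true before the translation. From now on we start from this law. The above bounds survive, and Jensen's inequality gives, for large $L$ and every $z$,
\begin{equation}\label{eq:rare}
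\Pr\Big(\int_{B(z,20M)}h\ge\frac\tau2\Big)\le M^{-6}\ \text{ at each level},\qquad
\EE|X|\le\frac{C\log\ell_1}{\log(1/\delta)}\,L^3 .
\end{equation}

\emph{Step 2: one ideal quasicrystal fits everywhere.} Let $\psi_n(z)$ be the nearest mark of level $n$, transported to $z$. By~\eqref{eq:rare}, Lemma~\ref{lem:low} and Theorem~\ref{thm:rg}(b), the poses $\psi_n(z)$ and $\psi_{n+1}(z)$ are within $M_n^C\ell_n^{-1/2}$ of each other, except with probability $2M_n^{-6}$. If $|z|\le\lambda_n$, the same holds for $\psi_n(z)$ and the transport of $\psi_n(0)$. The sums of these bounds over $n$ tend to $0$ as $\ell_1\to\infty$.

If $X$ avoids $B(z,10R)$, then $B(z,1)$ contains at most $Cr$ particles. When the level-$1$ energy near $z$ is less than $\tau/2$, their weights $c_\s$ are close to the values predicted by $\psi_1(z)$. In every case $B(z,1)$ contains at most $C_{\ell_1}$ particles, and $|c_\s|\le12$. Let $L\to\infty$ and then $n\to\infty$ in the joint law of $\omega$ and $\psi_n(0)$, along subsequences. We obtain a coupling of $\mu$ with a random pose $(\sA,\chi)$ such that, for every $z$,
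\begin{equation}\label{eq:fit}
\EE\sum_{(x,\s)\in\omega,\ x\in B(z,1)}\Big|c_\s-\sum_{k\in\sA}\chi(k)e^{\ii\kappa_\infty k\cdot x}\Big|\le\frac r{100}.
\end{equation}
Average the coupling over translations, which act on the pose by transport. Then take an ergodic component that still satisfies~\eqref{eq:fit} and has first marginal $\mu$. In it, $\sA$ is deterministic.

\emph{Step 3: the amplitudes.} For fixed $q\in\RR^3$, the limit $a_0(q)=\lim L^{-3}\sum_{x\in[0,L]^3}e^{-\ii q\cdot x}$ exists almost surely, and its modulus is constant. This is the ergodic theorem for the product of $\mu$ with a rotation. It also gives the existence of $a(k,\omega)$.

For the Poisson cloud, such a sum deviates from its mean by $rL^3/200$ with probability at most $e^{-crL^3}$. As $r\ge\log^2\ell_1$, this beats the density bound of Step~1. Moreover, $\omega$ and $\xi_1$ differ by at most $C_{\ell_1}|X|$ points. By~\eqref{eq:rare}, we conclude that $|a_0(0)-r|\le r/100$, and that $|a_0(q)|\le r/100$ for $q\ne0$. By~\eqref{eq:fit},
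\[
\Big|a(k,\omega)-\sum_{k'\in\sA}\chi(k')\,a_0\big(\kappa_\infty(k-k')\big)\Big|\le\frac r{100}.
\]
Hence $|a(k,\omega)|\ge r/2$, which proves (a).

\emph{Step 4: absence of periods.} The amplitudes are tail measurable, so they are nonzero constants in almost every extremal component of $\mu$. Translation by $d$ multiplies $a(k,\omega)$ by $e^{-\ii\kappa_\infty k\cdot d}$. If $d$ preserves such a component, then $e^{\ii\kappa_\infty k\cdot d}=1$ on the dense group generated by $\sA$, and so $d=0$. Ergodic decomposition now gives (b). If an extremal Gibbs state had a lattice of periods, its average over a unit cell would be a translation-invariant Gibbs state with periodic extremal components. This contradicts (b) and proves (c).
\end{proof}

\section{Discussion}

We have shown that central pair forces of finite range can produce a quasicrystal in three-dimensional space at positive temperature. The icosahedral directions arise by spontaneous symmetry breaking. Small changes of the potentials may alter the wavelength, but the twelve peaks remain the vertices of an exactly regular icosahedron.

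The model is an existence proof and does not describe a real alloy. The number of species is enormous, and the order is chemical: it lies in the arrangement of species on a disordered backbone. The theorem covers an open interval of temperatures and says nothing about ground states. In particular, it does not address the lattice problem of~\cite{MT}, which asks for a unique non-periodic ground-state measure. We have not classified all Gibbs states either.

It would be interesting to obtain the same conclusion for a few species and smooth potentials. Theorem~\ref{thm:rg} reduces this to a statement at a single scale, namely that some coarse-graining of the system is of class $\ell$.

\appendix
\section{Proof of the renormalization step}\label{app}

The first two subsections contain general lemmas. We then retune the parameters, define $T$, remove sparse holes, integrate out the fine marks, and average over the fine cloud. \emph{Fine} refers to level $\ell$ and \emph{coarse} to level $\ell'$. Lengths are in fine units unless stated otherwise, and $\Vor(y)$ is the Voronoi cell of $y$ in the coarse net.

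\subsection{Screening and rigidity}

In all systems below, the diameter, the number of windows and the data are at most $M^C$, and the centers of scale $s$ are $s$-separated. By the inequalities of Korn and Sobolev, for every ball $\sB$ and field $U$ there is a rigid field $\varrho$ with $\|\nabla(U-\varrho)\|_{L^2(\sB)}+\|U-\varrho\|_{L^6(\sB)}\le C\|e(U)\|_{L^2(\sB)}$. Hence
\begin{equation}\label{eq:korn}
|\Pi_a(U-\varrho)|\le C\|e(U)\|_{L^2(\sB)}\quad\text{for all windows inside $\sB$, of either scale.}
\end{equation}
A region is \emph{$s$-screened} if each of its points is within $2s$ of the center of a window of scale $s$, and no window of larger scale meets it.

\begin{lemma}[Screening]\label{lem:screen}
Suppose that two systems agree in $Z^{sr/10}$, and that the collar $Z^{sr/10}\setminus Z$ is $s$-screened. Then $\hh-\tilde\hh$ is negligible on $Z$, both pointwise and in $L^1$. If $Z$ is screened too, the conditional means and covariances of further windows inside $Z$ agree up to negligible errors. In that case the data may also differ by $\Pi\varrho$ with $\varrho$ rigid, and then the means are shifted by $\varrho$.
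\end{lemma}

\begin{proof}
Let $\cE(U;Z)=\int_Z\big(\langle Qe(U),e(U)\rangle+t|U|^2+\sum b_a|\Pi_aU|^2\big)$. At a screened point $z$, Korn's inequality gives
\begin{equation}\label{eq:mass}
\|U\|^2_{L^2(B(z,3s))}\le Cs^2\,\cE(U;B(z,3s)).
\end{equation}
Suppose that $(\cL+t+\Pi^*\Pi)U=0$ on $Z^{sr/20}$, and put $Z_j=Z^{20js}$. Compare $U$ with $fU$, where $f$ rises from $0$ to $1$ with slope $C/s$ in the middle of $Z_{j+1}\setminus Z_j$. For a window there, with center $x$, we have $|\Pi_a(fU)-f(x)\Pi_aU|\le Cs^{-1}\|U\|_{L^2(\operatorname{supp}b_a)}$. By minimality and~\eqref{eq:mass}, $\cE(U;Z_j)\le C\cE(U;Z_{j+1}\setminus Z_j)$. Iterating, we get
\[
\cE(U;Z^{10s})\le e^{-cr}\cE(U;Z^{sr/20}).
\]
Apply this with $t=0$ to the difference of the two minimizers (less $\varrho$), and to the differences of the columns of $G_0\Pi_a^*$. This settles $q$, the means and the covariances.

For the trace term, compare each system with the common part of the two, and let $G_t$ belong to the common part. The difference of the resolvents lies between $0$ and $\sum_aG_t\Pi_a^*\Pi_aG_t$, summed over the additional windows. A column $U$ of $G_t\Pi_a^*$ has energy at most $C/(1+t)$. So $\|U\|^2_{L^2(Z^{10s})}\le Ce^{-cr}/(t+t^2)$. By~\eqref{eq:formulas}, also $\|U\|_{L^2}^2\le M^Ct^{-1/2}$. The minimum of these bounds has integral at most $M^Ce^{-cr}$. The pointwise bound follows from the $L^1$ bound on $Z^{10s}$, because $\hh$ is $M^C$-Lipschitz.
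\end{proof}

We record two consequences. Suppose that two systems agree outside a bounded set $Z$ and on a screened collar inside it. By~\eqref{eq:total} and the lemma for the complement of $Z$,
\begin{equation}\label{eq:sum}
\int_Z(\hh-\tilde\hh)=\log\tilde\pi-\log\pi+\text{negligible}.
\end{equation}
Next, $|\Pi_aU|\le Cs^{-1}\|U\|_{L^2(\operatorname{supp}b_a)}$ for a window of scale $s$, and $\|\Pi G_0^{1/2}\|\le1$. Together with~\eqref{eq:mass}, this gives:
\begin{itemize}
\item[(R)] For further windows of scale $s_1$ inside an $s$-screened region, the conditional covariance is at most $1+C(s/s_1)^2$. The conditional mean is a linear function of the data, of Euclidean operator norm at most $Cs/s_1$.
\end{itemize}

\begin{lemma}[Low energy gives a common chart]\label{lem:low}
Suppose that any two points of $Z$ are joined in $Z$ by a path of length $\lesssim M$, and that $E=\int_{Z^2}h\le M^{11}$. Then the marks in $Z^r$ have size $\lesssim M^2P$ in the chart of any one of them. For their system, $h\ge\hh-\text{negligible}$ on $Z$. If $Z$ is a ball, the marks whose windows lie inside $Z$ have size at most $C\sqrt{1+E}$ in a suitable chart.
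\end{lemma}

\begin{proof}
The part of $Z^2$ where $p\ge2P$ has volume at most $E/P^3$. So neighboring marks in $Z^r$ have size $\lesssim P$ in each other's charts. Along a path, the rotations add up to $\lesssim MP$ and the displacements to $\lesssim M^2P$. Thus the value of $\hh$ in~\eqref{eq:h} is less than $P^3$, and Lemma~\ref{lem:screen} gives the second claim. The third follows from~\eqref{eq:korn} for $\bar U$, since $q$ also bounds the residuals $Y_a-\Pi_a\bar U$.
\end{proof}

\subsection{Two operations on expansions}

We now allow any bounded local density $h\ge0$ in~\eqref{eq:expansion}, and we let the defects sit on the coarse net. Radii and ranges of dependence are $\lesssim M$, and $|v|\lesssim\varepsilon P^3$. So the integral of $|v|$ over a ball of radius $\lesssim M$ is $\lesssim M^{-137}$. Put $\gamma=M^{-272}$ and $Z_y=B(y,6r'M)$. For coarse net points $y$ of one color, the balls $Z_y$ are disjoint.

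\begin{lemma}[Local replacement]\label{lem:replace}
Let $F$ have an expansion with weight $\alpha$ and cost $\tau_1\ge M^{10}$. For each $y$ of a given color, let $\sigma_y$ be a set of fine marks in $\Vor(y)$, possibly empty. Assume that on $Z_y$ the densities $h,v$ do not depend on $\sigma_{y'}$ for $y'\neq y$. Let $\hat h\ge0$ and $\hat v$ be invariant local densities that depend on no $\sigma_y$ and equal $h,v$ outside $\bigcup Z_y$. Suppose that
\begin{equation}\label{eq:local}
\Big|\int e^{-\int_{Z_y}(h+v)}d\sigma_y-e^{-\int_{Z_y}(\hat h+\hat v)}\Big|\le\gamma\,e^{-\int_{Z_y}\hat h}+e^{-2\tau_1},
\end{equation}
and that this also holds with $v=\hat v=0$. Then $\int F\prod d\sigma_y$ has an expansion with densities $\hat h,\hat v$ and weight $(1+1/M)\alpha+C\gamma$. The cost decreases by $\lesssim M^3$. The radius grows by at most $12r'M$ plus the range of the densities.
\end{lemma}

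\begin{proof}
Let $E_yf=e^{\int_{Z_y}(\hat h+\hat v)}\int fe^{-\int_{Z_y}(h+v)}d\sigma_y$. We must expand $\sum_X(\prod_yE_y)K(X)$.

If $Z_y$ misses $X^\rho$, then $E_y$ just multiplies by $E_y1=1+\delta_y+\delta_y'$. By~\eqref{eq:local} we can arrange that $|\delta_y|\le2\gamma$ and $|\delta'_y|\le2\exp(-2\tau_1+\int_{Z_y}\hat h)$. Multiply out. Record a factor $\delta_y$ as a soft defect at $y$, and a factor $\delta_y'$ as a hard one.

For the other $y$, of which there are $\lesssim|X|$, insert the bound (E2). The integrals then factorize over $y$. If $Z_y$ meets a hole, its factor is at most $\exp(r^CM^3+\int_{Z_y}\hat h)$, because $h\ge0$ and each of the at most $CM^3$ marks ranges over a mass at most $\ell^C$. We include $Z_y$ in the enlarged hole. Otherwise the factor is at most
\[
(1+M^{-100})+2\exp\Big(-2\tau_1+\int_{Z_y}\hat h\Big).
\]
Split the term in proportion to these two summands, and record the second part as a new hard defect at $y$.

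All these operations are local and multiplicative over distant parts, so (E1) holds. Adding up the possible origins of each defect gives (E2).
\end{proof}

\begin{lemma}[Absorption]\label{lem:absorb}
In coarse units, let $F$ have an expansion with radius $1\le\rho_1\lesssim1$ and weight $\alpha\le1/M$. Suppose that $|K(\{x\})|\le\alpha_1\le\alpha$ for single soft defects $x$. Then $F$ has an expansion with the same $h$, radius $10\rho_1$ and weight $\lesssim\alpha^2$. The density $v$ changes by at most $C\alpha_1$, and the cost decreases by $\log(1/\alpha)$.
\end{lemma}

\begin{proof}
Put $k_x=K(\{x\})$ for soft $x$. Add $-\log(1+k_x)$ to $v$, spread over $B(x,1)$. To compensate, multiply $\sum K(X)$ by $\prod_x(1+j_x)$, where $j_x=-k_x/(1+k_x)$. Multiply out, recording $j_x$ as a soft defect at $x$ and merging it with any soft defect already there. The weight is now at most $C\alpha$. Since $k_x+j_x+k_xj_x=0$, only sets in which every soft defect has another defect within $2\rho_1$ contribute.

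From such a set keep all hard defects. Among the soft defects farther than $2\rho_1$ from all hard ones, keep a maximal $5\rho_1$-separated subset. Every defect is within $5\rho_1$ of the kept set $\hat X$, and every kept soft defect has a discarded soft neighbor of its own. Sum the terms with a given $\hat X$. Apart from the factor for the holes, the sum is at most
\[
(C\alpha)^{|\hat X|}(C\rho_1^3\alpha)^{|\hat X\setminus\hat X_{\rm h}|}(1+C\alpha)^{C\rho_1^3|\hat X|}.
\]
A hard defect takes its second factor $\alpha$ from its cost.
\end{proof}

\subsection{Retuning the wavenumber and the elastic constants}

For an invariant local density $f$ and a smooth field $W$, let $\langle f\rangle_W$ be the expectation of $f(0)$ in the following ensemble. The cloud is Poisson, and $f(0)$ counts as $0$ if there is a violation within distance $2\rho$. The marks are the data of the Gaussian model for the field $U+W$. They are read in the chart with center $0$, $O=1$ and a uniformly random character $\chi_0$.

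Only $\lesssim1$ marks are involved, and their covariance is at least $1$. So derivatives in $W$ can be put on the Gaussian density, and no smoothness of $f$ is needed. If $|f|\lesssim\varepsilon\bar p^{\,3}$, then $\langle f\rangle_W$ and its derivatives of bounded order are
\begin{equation}\label{eq:smooth}
\lesssim\varepsilon(1+\|W\|)^3,\qquad\|W\|=\|W\|_{C^1(B(0,2\rho))}.
\end{equation}

Let $W_e$ be the linear field with strain $e$ and no rotation. The function $\Phi(e)=\langle v\rangle_{W_e}$ is $H$-invariant. Put $\tilde Q=Q+\Phi''(0)$. By~\eqref{eq:schur} there is a number $d$ with $d\,\tilde Q\mathbf 1=-\Phi'(0)$, and $|d|\lesssim\varepsilon$. Put $\tilde\kappa=\kappa+gd$, and let $\tilde h$ be the density~\eqref{eq:h} for $(\tilde\kappa,\tilde Q)$. The change of $\kappa$ subtracts $\Pi W_{d\mathbf 1}$ from the coordinates, up to a negligible error. It changes $\vartheta$ by $\lesssim\varepsilon/P$. So $|h-\tilde h|\lesssim\varepsilon\bar p^{\,2}$.

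Linear fields solve $\cL W=0$. By the proof of Lemma~\ref{lem:screen}, adding $\Pi W_e$ to the data therefore adds $W_e$ to $\bar U$ near $0$, up to a negligible error. For $|e|\le1$ this gives, up to negligible errors,
\[
\langle h\rangle_{W_e}=\mathrm{const}+\tfrac12\langle Qe,e\rangle,\qquad
\langle\tilde h\rangle_{W_e}=\mathrm{const}+\tfrac12\langle\tilde Q(e-d\mathbf 1),e-d\mathbf 1\rangle .
\]
The third derivatives in $e$ are $\lesssim1$, so by interpolation the errors are less than $\varepsilon^2$ in $C^2$. Put $\tilde v=v+h-\tilde h+\mathrm{const}$, with a suitable constant of size $\lesssim\varepsilon$. Then $|\tilde v|\lesssim\varepsilon\bar p^{\,3}$, and
\begin{equation}\label{eq:tuned}
\text{the value, gradient and Hessian of $e\mapsto\langle\tilde v\rangle_{W_e}$ at $0$ are $\lesssim\varepsilon^2$.}
\end{equation}
This remains true when the ensemble is defined with $(\tilde\kappa,\tilde Q)$, since its means and covariances move by $\lesssim\varepsilon$. The normalization of the measure on each mark changes negligibly, and we include this change in $\tilde v$.

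From now on $\kappa,Q,h$ denote the new objects, and $v(z)$ is the average of $\tilde v$ over $B(z,\ell^{-1/8})$. The expansion of $F$ holds with the same $K$, with weight $2\varepsilon^2$ and radius $\rho+1$. We continue to write $\rho$ for the radius.

\subsection{The coarse marks}

Put $P_0=M^{5.1}$ and $\sB_y=B(y,M/3)$. A pose at the coarse net point $y$ is \emph{plausible} if more than half of the fine marks in $\sB_y$ have size at most $P_0$ in its chart. Choose a plausible pose uniformly. In its chart, replace by $0$ the coordinates of each fine mark in $\sB_y$ of size more than $rP_0$. Sample $\psi'_y$ from the Gaussian conditional law of the window $(y,M)$ given these data, conditioned to have size at most $P$. With probability $e^{-\ell}$, and also when the plausible poses have measure zero, sample $\psi'_y$ uniformly instead.

The resulting density satisfies $e^{-2\ell}\le T_y\le1$. We put $T=\prod T_y=e^{-\int h_T}$, where $h_T\ge0$ spreads $-\log T_y$ evenly over $\sB_y$. The kernel tolerates a few wrong marks:
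\begin{itemize}
\item[(T)] Suppose that in some chart all but at most $M^{1/2}$ of the marks in $\sB_y$ have size at most $M^{5.06}$. Then $T_y$ is an average of Gaussian conditional densities, for data that are correct at these marks and have size at most $CrP_0$ at the exceptional ones. This holds up to a negligible relative error and an additive error $e^{-M^{12}}$.
\end{itemize}
Indeed, the poses close to this chart are plausible. The chart of any plausible pose differs from it by a rigid field whose coordinates are at most $2P_0$ at a third of the net points in $\sB_y$. These points do not fit in a slab of width $cM$, and the field is affine. So its coordinates are at most $CP_0$ throughout $\sB_y$, and only exceptional marks are replaced. Now (T) follows from Lemma~\ref{lem:screen} and (R).

Together with Lemma~\ref{lem:low}, this argument also proves Theorem~\ref{thm:rg}(b).

\subsection{Removing sparse holes}

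Put $m=M^{1/10}$ and $N=M^{c_0}$, with a small absolute constant $c_0$. We now raise the cost from $\tau$ to $N\tau/2$.

Fix a set $D$ of fine net points, and all fine and coarse marks. Define the measure
\[
\sE(Z)=\tau|D\cap Z|+\int_{Z\setminus D^\rho}h+\int_Zh_T .
\]
Call $x\in D$ \emph{heavy} if $\sE(B(x,10M))\ge N\tau$. Let $D'$ be a maximal $20M$-separated set of heavy points. Divide $D$ into clusters by linking points at distance at most $10m$. A cluster is \emph{sparse} if it is not contained in $(D')^{50M}$. Let $A$ be the set of fine net points within $m+1$ of a sparse cluster. It is determined by $D$ and $D'$, and $|A|\le Cm^3|D|$.

\begin{lemma}[Filling sparse holes]\label{lem:heal}
There is a set of values of the marks on $A$, of measure at least $e^{-C|A|}$, such that for the modified configurations
\[
\int_{\TT\setminus(D')^{100M}}(h+h_T)\le\sE(\TT)-\frac\tau4|D|-\frac{N\tau}2|D'|.
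\]
Here $\sE$ refers to the original configuration.
\end{lemma}

\begin{proof}
\emph{One cluster.} A sparse cluster contains a point $x$ that is not heavy. So it has fewer than $N$ points and diameter at most $10Nm$. Take the balls of radius $3\rho$ around the points of $D\cap B(x,10M)$. Replace two intersecting balls by the smallest ball containing both, until all are disjoint. Then reduce each radius by $\rho$. The resulting balls contain the $2\rho$-neighborhoods of these points, are $2\rho$ apart, and have total radius at most $3N\rho$. Let $\cH$ be their union, and $\cH_0$ the part belonging to our cluster.

Choose a ball $\sB$ about $x$, of radius between $7M$ and $8M$, whose boundary avoids $\cH^\rho$. Lemma~\ref{lem:low} applies to $\sB\setminus\cH$. Form the system of the net points in $\sB^r$, with the true data within distance $r$ of $\sB\setminus\cH$ and zero data elsewhere. Its minimizer satisfies $\int_{\sB\setminus\cH}q(\bar U)\le N\tau+1$.

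Write $S_Z(U)=\frac12\int_Z\langle Qe(U),e(U)\rangle$. A field on a shell of width $1$ around a ball of $\cH$ extends into the ball, with $S$ multiplied by at most $J=(N\rho)^C$. To see this, apply Korn's inequality along chains of small overlapping balls in the shell, subtract a rigid field, and reflect with a cutoff. Let $U_1$ be the extension of $\bar U|_{\sB\setminus\cH}$ to $\sB$.

Let $O$ be the $m$-neighborhood of the cluster, and let $U_2$ minimize $S_O$ among fields equal to $U_1$ outside $O$. Extend $\bar U-U_2$ from $O\setminus\cH_0$ into $\cH_0$, and call the result $f$. It vanishes on $\partial O$, so it is $S_O$-orthogonal to $U_2$. Therefore
\begin{align*}
S_{O\setminus\cH_0}(\bar U)&\ge S_O(U_2)-S_{\cH_0}(U_2)-2\sqrt{JS_{\cH_0}(U_2)S_{O\setminus\cH_0}(f)}+S_{O\setminus\cH_0}(f)\\
&\ge S_O(U_2)-(1+J)S_{\cH_0}(U_2).
\end{align*}
The field $U_2$ solves an elliptic system with constant coefficients in $O$. So $|e(U_2)|^2\le Cm^{-3}S_O(U_2)\le Cm^{-3}JN\tau$ on $\cH_0$. For small $c_0$ we get $(1+J)S_{\cH_0}(U_2)\le\tau/100$.

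Give the windows meeting $\cH_0$ the data $\Pi_aU_2$. Give the other windows meeting $O$ the data $\Pi_aU_2+Y_a-\Pi_a\bar U$. Allow a further error of norm at most $1$ at each point of $A$ near the cluster. Test the new minimization problem with $U_2$ in $O$ and $\bar U$ outside. Its minimum is at most $\int_{\RR^3\setminus\cH_0}q(\bar U)+\tau/50$.

By~\eqref{eq:korn} for $U_2$, there is a chart in which the new marks, and the old marks whose windows lie in $\sB\setminus\cH$, have size at most $C\sqrt{JN\tau}\le M^{5.05}$. So $\vartheta=0$ on $O^{2r}$ after the change. The last two terms of $\hh$ do not depend on the data, and their integral over $\cH_0$ is $\lesssim N^3$. By~\eqref{eq:sum}, the new integral of $h$ over $O^{2r}$ exceeds the old integral over $O^{2r}\setminus D^\rho$ by at most $\tau/10$.

\emph{All clusters.} The sets $O^{2r}$ of different clusters are far apart, so we can treat all sparse clusters at once. Each affects at most one factor $T_y$. If $\sB_y$ meets a ball of $\cH$ that belongs to a non-sparse cluster, then $\sB_y\subset(D')^{100M}$, and $T_y$ does not enter the left-hand side of the claim.

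Otherwise, (T) applies to the new configuration without exceptions. Here we use that the charts of nearby clusters agree up to $CM^{5.05}$, as in the proof of (T). It applies to the old configuration with at most $CNm^3\le M^{1/2}$ exceptions. By (R), the conditional means differ by $\lesssim M^{-1}M^{1/4}P_0=M^{4.35}$. The old value of $-\log T_y$ is at most $N\tau$, so it increases by $\lesssim M^{4.35}\sqrt{N\tau}$. This is less than $\tau/10$.

Thus the left-hand side of the claim is at most $\tau|D|/4$ plus the part of the two integrals in $\sE$ that lies outside $(D')^{10M}$. The rest of $\sE(\TT)$ is at least
\[
\frac\tau2|D|+\frac12\sum_{x\in D'}\sE(B(x,10M))\ge\frac\tau2|D|+\frac{N\tau}2|D'|.\qedhere
\]
\end{proof}

Consider the term of $FT$ indexed by $X$, and put $D=X_{\rm h}$. Its modulus is at most $(2\varepsilon^2)^{|X|}e^{-\int v-\sE(\TT)}$. Split it according to the value of $D'$. Integrate each part over the marks on $A$. Then multiply it by the probability density for these marks that is proportional to
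\[
\exp\Big(-\int_{\TT\setminus(D')^{100M}}(h+h_T)\Big).
\]
This does not change $\int FT\,d\psi$. By Lemma~\ref{lem:heal}, and since $\ell^{C|A|}\le e^{\tau|D|/4}$, the new term divided by $e^{-\int(h+h_T+v)}$ has modulus at most
\[
(4\varepsilon^2)^{|X|}\exp\Big(-\frac{N\tau}2|D'|+\int_{(D')^{100M}}(h+h_T)\Big).
\]
In this quotient, everything outside $X^{200M}$ cancels, and it factorizes over distant parts of $X$. Declare the points of $D'$ hard and all other defects soft. Move each defect to the nearest coarse net point, and add up the terms with the same image.

We obtain a function with the same $\psi$-integral as $FT$. It has an expansion on the coarse net with densities $h+h_T$ and $v$, radius $300M$, weight $CM^3\varepsilon^2\le\gamma$, and cost $\tau_1=N\tau/2$.

\subsection{Integrating out the fine marks}

Let $I$ be a set of fine net points. For $z\in\TT$, take the chart of the nearest coarse mark. Form the system of the coarse marks and the marks of $I$ in $B(z,r'M)$, and let $p'(z)$ be their largest size. Define $h_I$ as in~\eqref{eq:h}, with $p'/P'$ in place of $p/P$ and $M^{-3}P'^3$ in place of $P^3$. In coarse units, $M^3h_\varnothing$ is exactly the density~\eqref{eq:h} for $\ell'$, $M\kappa$ and $Q$.

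Put $v_I(z)=v(z)$ if $I$ contains all fine net points in $B(z,\rho)$. Otherwise, let $v_I(z)$ be the Gaussian conditional expectation of $v(z)$ given this system if $p'(z)\le2P'$, and $0$ if not.

We pass twice through the colors of the coarse net, using Lemma~\ref{lem:replace} for each color.
\begin{itemize}
\item In the first pass $\sigma_y$ is empty. On $\Vor(y)$ we replace $h+h_T$ by $h_I$, where $I$ is the whole fine net.
\item In the second pass $\sigma_y$ consists of the fine marks in $\Vor(y)$. We remove their points from $I$, in both $h_I$ and $v_I$.
\end{itemize}
It remains to check~\eqref{eq:local}. Let $E_*=M^{10.1}$.

\begin{lemma}\label{lem:moderate}
If one of the non-negative densities occurring in the two passes has integral at most $E_*$ over $Z_y$, then in some chart all marks still present in $B(y,3r'M)$ have size at most $C\sqrt{E_*}$. In the chart of $\psi'_y$ they have size at most $M^6$.
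\end{lemma}

\begin{proof}
Consider a cell $\Vor(y')\subset Z_y$. If it carries $h_I$, it contains a point with $p'\le2P'$, which controls all marks present within $r'M$. If it still carries $h+h_T$, then Lemma~\ref{lem:low} shows that (T) applies without exceptions. As $-\log T_{y'}\le E_*$, the factor $T_{y'}$ is the Gaussian conditional density up to a negligible relative error, and $\psi'_{y'}$ has size at most $M^7$ in the chart of (T). Across neighboring cells that all carry $h+h_T$, the fine marks are linked as in Lemma~\ref{lem:low}.

Chaining these bounds, all marks present in $B(y,5.5r'M)$ have size $\lesssim M^{23}$ in each other's charts. So the values of $\hh$ in the definition of $h_I$ are $\lesssim M^{52}$, which is less than $M^{-3}P'^3$. Now let $\hh$ belong to the system of all these marks. On each cell meeting $B(y,4r'M)$, the integral of our density is at least $\int\hh$, up to a negligible error. For $h_I$ this follows from Lemma~\ref{lem:screen} with $s=M$. For $h+h_T$ it follows from Lemma~\ref{lem:screen} and~\eqref{eq:sum} with $s=1$: adding the window $(y',M)$ increases $\int_{\Vor(y')}\hh$ by $-\log T_{y'}$, and the other coarse windows are screened off. Finally, apply~\eqref{eq:korn}.
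\end{proof}

In the first pass, suppose that the old or the new density has integral at most $E_*$ over $Z_y$. Then $\vartheta=0$ on $\Vor(y)$ for both. By (T) and~\eqref{eq:sum}, the two integrals differ negligibly. If both integrals exceed $E_*$, then both terms on the left of~\eqref{eq:local} are at most $2e^{-E_*}$. In either case~\eqref{eq:local} holds.

In the second pass, use the chart of $\psi_y'$. If some retained mark in $B(y,3r'M)$ has size more than $M^6$, then by the lemma both terms on the left of~\eqref{eq:local} are at most $\exp(r^CM^3-E_*)$. The same bound holds for the part of the integral where some mark of $\sigma_y$ has size more than $M^9$.

On the remaining set, $\vartheta=0$ on $B(y,1.5r'M)$. Outside this ball the densities do not change and do not depend on $\sigma_y$. By~\eqref{eq:sum}, $e^{-\int_{Z_y}(h-\hat h)}$ is the Gaussian conditional density of $\sigma_y$, up to a negligible relative error. By (R), this law has mean $\lesssim M^{8.5}$ and covariance at most $CM^2$. So the restriction to size $M^9$ removes negligible mass. This proves~\eqref{eq:local} for $v=0$.

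By the tower property and Lemma~\ref{lem:screen}, the conditional expectation of $\int_{Z_y}v$ is $\int_{Z_y}\hat v$, up to a negligible error. Both integrals are $\lesssim M^{-137}$. So exponentiation creates an error $\lesssim M^{-274}$, which is less than $\gamma$. This proves~\eqref{eq:local}.

After these $Cr'^9$ steps we have an expansion of $\int FT\,d\psi$ with densities $h_\varnothing,v_\varnothing$. Its weight is $\lesssim\gamma$, its cost is at least $N\tau/3$, and its radius is at most $Cr'^{10}M$.

\subsection{Averaging over the fine cloud}

Let $\xi^0$ be the unconditioned Poisson cloud. Delete all points involved in a violation of (V1) or (V2). Then complete the cloud so as to cover one cell $\Vor(y)$ after another, in the order of the coarse colors, with independent randomness for each cell. The result $\xi$ is valid. Near any point it depends only on the random input within distance $Cr'^9M$, and it equals $\xi^0$ away from violations.

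Let $f_y$ be the indicator of a violation by $\xi^0$ in $\Vor(y)$. Up to a constant, integration with respect to $\nu$ is the expectation with the factor $\prod_y(1-f_y)$. Put $\bar v=\EE v_\varnothing$, and write
\[
(1-f_y)\exp\Big(-\int_{\Vor(y)}(v_\varnothing-\bar v)\Big)=1+\delta_y .
\]
Each $f_y$ is independent of all but boundedly many others, and $\EE f_y\le e^{-cr}$. Hence $|\EE\delta_y|\le\gamma$, and $\EE\prod_{y\in\mathcal Y}|\delta_y|\le M^{-136|\mathcal Y|}$ for every set $\mathcal Y$.

Multiply out $\prod(1+\delta_y)$, record each $\delta_y$ as a soft defect, and take expectations. These factorize over distant parts. The bound (E2) passes through the expectation, since $h_\varnothing$ does not depend on $\xi$. We obtain an expansion of $F'$ with densities $h_\varnothing,\bar v$ and weight $2M^{-136}$, in which single soft defects have $|K|\lesssim\gamma$.

Pass to coarse units and apply Lemma~\ref{lem:absorb} twice. The weight becomes $\lesssim M^{-544}$, which is less than $\varepsilon'^2$. The cost is at least $N\tau/4\ge\tau'$, if $10\theta<c_0$. The radius is at most $Cr'^{10}\le\rho'$. The new density $v'$ differs from $M^3\bar v$ by $\lesssim M^{-272}$. Since $\varepsilon'=\varepsilon M^{-200\theta}$, the next lemma finishes the proof of Theorem~\ref{thm:rg}.

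\begin{lemma}[Contraction]
With $p_*=1+\min\{p'(z),P'\}$, we have $|\bar v(z)|\lesssim\varepsilon M^{-7/2}p_*^3$.
\end{lemma}

\begin{proof}
We may assume that $p'(z)\le2P'$, and we center the chart at $z=0$. Up to a negligible probability, $\xi=\xi^0$ near $0$. Given the coarse windows, the Gaussian field is $W+U^\circ$, with $W$ deterministic and $U^\circ$ centered. Neither $W$ nor the law of $U^\circ$ depends on $\xi$. By~\eqref{eq:formulas} and scaling,
\begin{equation}\label{eq:W}
|\nabla^jW|\lesssim p_*M^{-1/2-j}\qquad(0\le j\le3).
\end{equation}
Define $\Psi(W)$ like $\langle\tilde v\rangle_W$, with $U^\circ$ in place of $U$. It obeys the bounds~\eqref{eq:smooth}.

\emph{The phases are uniform.} We claim that $\bar v(0)=\Psi(W)$ up to a negligible error. What must be shown is that the character $\chi_0$ of the chart can be replaced by a uniform one. Recall that $v(0)$ is the average of $\tilde v(b)$ over $|b|\le\ell^{-1/8}$. Translating by $-b$ preserves the Poisson law and multiplies $\chi_0(k)$ by $e^{\ii\kappa k\cdot b}$. It changes the law of the coordinates negligibly in total variation. Adding a constant $w_0$ with $|w_0|\le\ell^{-1/8}$ to the phason field also changes this law negligibly, and it is equivalent to multiplying $\chi_0(k)$ by $e^{\ii gk^*\cdot w_0}$.

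So we may shift $\chi_0$ by a uniform point of a product of two balls in $\RR^3\times\RR^3$, with radii of order $\ell^{7/8}$ and $\ell^{-5/8}$. Multiplication by $\varphi^{-3}$ on $\LL$ induces an automorphism of the torus of characters. It contracts the first factor by $\varphi^3$ and expands the second by $\varphi^3$. A suitable power makes both radii of order $\ell^{1/8}$. The image of such a product in the torus is uniform up to $C\ell^{-1/8}$ in total variation. This proves the claim.

\emph{Taylor expansion.} Adding a constant field does not change $\Psi$. Adding an infinitesimal rotation changes it negligibly, by a change of chart and the isotropy of $\tilde v$ and of the cloud. So we subtract from $W$ the rigid field with the same value and rotation at $0$. By~\eqref{eq:W}, what remains is $W=W_e+W_2+W_3$, where $W_2$ is a homogeneous quadratic polynomial and
\[
\|W_e\|\lesssim p_*M^{-3/2},\qquad\|W_2\|\lesssim p_*M^{-5/2},\qquad\|W_3\|\lesssim p_*M^{-7/2}.
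\]
If $p_*\ge M^{3/2}$, the lemma follows from~\eqref{eq:smooth}. Assume that $p_*<M^{3/2}$.

Let $\Phi_1$ and $\Phi_2$ be the first and second derivatives of $W\mapsto\langle\tilde v\rangle_W$ at $0$. The inversion $-1\in H$ maps $W_2$ to $-W_2$, so $\Phi_1[W_2]=0$. By~\eqref{eq:tuned} and~\eqref{eq:smooth},
\[
|\Phi_1[W]|\lesssim\varepsilon^2+\varepsilon p_*M^{-7/2},\qquad
|\Phi_2[W,W]|\lesssim\varepsilon^2+\varepsilon p_*^2M^{-4}.
\]
The constant term is $\lesssim\varepsilon^2$, and the third-order remainder is $\lesssim\varepsilon p_*^3M^{-9/2}$. Hence $|\langle\tilde v\rangle_W|\lesssim\varepsilon p_*^3M^{-7/2}$.

It remains to compare $\langle\tilde v\rangle_W$ with $\Psi(W)$. The unconditioned field is $U^\circ+\widehat W$, where $\widehat W$ is independent of $U^\circ$ and is the conditional mean for random Gaussian coarse data. It is centered, and it satisfies~\eqref{eq:W} with $p_*$ replaced by a random variable whose moments are $\lesssim1$. We remove its rigid part as well. Then $\langle\tilde v\rangle_W=\EE\Psi(W+\widehat W)$ up to a negligible error, and so
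\[
\big|\langle\tilde v\rangle_W-\Psi(W)-\tfrac12\EE\,\Psi''(W)[\widehat W,\widehat W]\big|\lesssim\varepsilon M^{-9/2}.
\]
The same decomposition and~\eqref{eq:smooth} give $\|\Psi''(W)-\Phi_2\|\lesssim\varepsilon p_*M^{-3/2}$. As above, $\EE|\Phi_2[\widehat W,\widehat W]|\lesssim\varepsilon M^{-4}$. Hence $|\Psi(W)|\lesssim\varepsilon p_*^3M^{-7/2}$.
\end{proof}

\end{document}
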